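\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\bG}{{\bf G}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGU}{PGU}

\title{Automorphism groups of curves beyond the Hurwitz bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a group of automorphisms of a curve of genus $g\geq 2$ in characteristic $p>0$. First we prove that $|G|\leq 2^{19}N^3(g-1)$ if $G$ has a faithful representation of dimension $N$ in some characteristic other than $p$. We deduce a structure theorem for all groups with $|G|>c\,g(\log g)^3$, where $c$ is an absolute constant. Such a group has three layers: a $p$-group, a central product of groups of Lie type in characteristic $p$, and a cyclic, dihedral or affine group acting on a rational quotient of the curve. The order of magnitude $g(\log g)^3$ is optimal.

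When $|G|\geq g^{1+\varepsilon}$, the Lie ranks and the nilpotency class of the $p$-group are bounded in terms of $\varepsilon$. Conversely, every family of simple groups of Lie type in characteristic $p$ occurs in this range for some $\varepsilon>0$.
\end{abstract}

\section{Introduction}

When a finite group $G$ acts faithfully on a curve of genus $g\geq2$ in characteristic zero, Hurwitz's theorem gives $|G|\leq84(g-1)$. In characteristic $p$, wild ramification destroys this bound. The best known counterexamples are the Hermitian, Suzuki and Ree curves, and the curves $W^p-W=XR(X)$ with $R$ additive. Lehr and Matignon \cite{LM} studied the latter because of their role in the wild monodromy of $p$-adic curves. In all these examples $G$ is assembled from $p$-groups, cyclic groups and groups of Lie type in characteristic $p$. Our purpose is to prove that this is always so once $|G|$ exceeds the Hurwitz bound by a factor of order $(\log g)^3$, and that no smaller factor will do.

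Earlier work mostly concerns much larger groups. Stichtenoth \cite{St} proved that $|G|=O(g^4)$, and Henn \cite{He} listed the curves with $|G|\geq8g^3$. For the quadratic range see \cite{GK} (even genus), \cite{Mo} (orbit structure), \cite{Ro} ($p$-groups) and \cite{Ta} ($p$-rank zero). Sharp bounds were recently found for ordinary curves \cite{KT}, and for solvable groups on curves of positive $p$-rank in odd characteristic \cite{Kz}. The $p$-groups with $|G|>\frac{2p}{p-1}g$, called big actions, are the subject of \cite{MR}. Guralnick \cite{Gu} restricted the composition factors of monodromy groups of covers of fixed genus. We know of no earlier structure theorem for arbitrary curves and groups below the quadratic range.

We first collect the numerical results. In all the statements $C$ is a curve of genus $g\geq2$ over an algebraically closed field $k$ of characteristic $p>0$, and $G\subset\Aut_kC$.

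\begin{theorem}\label{A}

a) {\rm[Theorem \ref{cubic}, \S\ref{examples}]} If $G$ has a faithful representation of dimension $N\geq1$ over a field of characteristic $\neq p$, then
$$|G|\leq2^{19}N^3(g-1).$$
The exponent $3$ is optimal for every $p$.

b) {\rm[Proposition \ref{pgroup}, \S\ref{examples}]} If $G$ is a $p$-group of nilpotency class at least $c\geq2$, then
$$g\geq\frac{p-1}{2}\left(\frac{|G|}{p}\right)^{1-1/c}.$$
Equality occurs for $c=2$, and the exponent is optimal for $c<p$.
\end{theorem}

Applied to the faithful representation on $H^1(C,{\mathbb Q}_\ell)$, part a) gives Stichtenoth's quartic bound, with a worse constant. Its interest is that $N$ is usually much smaller than $g$. The case $c=2$ of b) is the quadratic bound of \cite{St} and \cite{LM}. Our main result is the following.

\begin{theorem}\label{B}
There is an absolute constant $c_1$ with the following property. If $|G|>c_1\,g(\log g)^3$, then $G$ has normal subgroups $P\subset L$ such that:

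a) $P$ is the largest normal $p$-subgroup of $G$;

b) $L/P$ is a central product, possibly empty, of quasisimple groups of Lie type in characteristic $p$;

c) $C/L\simeq\PP^1$, and $G/L$ is cyclic, dihedral, or a group of maps $x\mapsto\alpha x+\beta$.

There is an absolute constant $c_2>0$ such that, for every $p$, this conclusion fails for actions of arbitrarily large genus with $|G|>c_2\,g(\log g)^3$.
\end{theorem}

For example, if $G$ is solvable and above the threshold, then $C/P$ is rational and $G/P$ is cyclic or dihedral. The theorem is an analogue for curves of the theorem of Larsen and Pink on finite linear groups \cite{LP}. In the polynomial range the layers also have bounded complexity.

\begin{theorem}\label{C}

a) Let $0<\varepsilon\leq1$. If $|G|\geq g^{1+\varepsilon}$ and $g\geq g_0(\varepsilon)$, then the Lie ranks of the factors of $L/P$ have sum $O(1/\varepsilon)$, and $P$ has nilpotency class $O(1/\varepsilon^2)$. The function $g_0$ and the implied constants do not depend on $p$.

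b) Fix $p$ and a Lie type, twisted or not. There is $\varepsilon>0$ such that every sufficiently large simple group $T$ of this type in characteristic $p$ acts faithfully on a curve over $k$ of genus $g\geq2$ with $|T|\geq g^{1+\varepsilon}$.
\end{theorem}

\begin{corollary}
Fix $k$ and an infinite set of isomorphism classes of non-abelian finite simple groups. The following are equivalent.

i) For some $\varepsilon>0$, all but finitely many of these groups $T$ act faithfully on a curve of genus $g\geq2$ with $|T|\geq g^{1+\varepsilon}$.

ii) All but finitely many are of Lie type in characteristic $p$, and their ranks are bounded.
\end{corollary}

The idea is that a large ratio $|G|/g$ forces an upper ramification jump with a large denominator, while the dimension of a representation bounds such denominators. The difficulty is that the terms in the Hurwitz formula can almost cancel. Proposition \ref{local} controls this cancellation. The classification of finite simple groups is used in Lemma \ref{simple}, and hence in Theorems \ref{B} and \ref{C} a), but not in Theorem \ref{A}. We have not tried to optimize the constants.

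\section{Notations}

\begin{itemize}
\item Curves are smooth, projective and connected over $k$. We put
$$h=h(C,G)=|G|/(2g-2).$$
Logarithms are to base $2$. The notation $A\ll B$ means $A\leq cB$ with $c$ absolute, except in \S\ref{realization}.

\item A {\it $p'$-representation} is a finite dimensional representation over a field of characteristic $\neq p$, possibly zero. The lower central series of a group $\Sigma$ is $\gamma_j(\Sigma)$, and $\Sigma'=\gamma_2(\Sigma)$.

\item A {\it local group} is the Galois group $I$ of a finite Galois extension of $k((t))$, with its filtrations $I_j$ and $I^v$ \cite[Ch.~IV]{Se}. We write $I=S\rtimes\Z/m\Z$ with $S=I_1$, and call $I$ {\it wild} if $S\neq1$. The group $S$ is itself a local group, and $I^v=S^{mv}$ for $v>0$.

\item We put
$$\delta(I)=\int_0^\infty\Big(1-\frac1{|I^v|}\Big)dv=\frac1{|I|}\sum_{j\geq1}(|I_j|-1),\qquad s(I)=\delta(I)-\frac1{|I|}.$$
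If $I_y$ is an inertia group above a branch point $y\in C/G$, the Hurwitz formula reads
\begin{equation}\label{RH}
\frac1h=2g(C/G)-2+\sum_y\big(1+s(I_y)\big).
\end{equation}

\item The Swan conductor $\Sw\pi=\int_0^\infty\operatorname{codim}\pi^{I^v}\,dv$ of a representation $\pi$ in characteristic zero is an integer \cite[Ch.~VI]{Se}. If $\pi$ is irreducible and non-trivial on $S$, then $\Sw\pi/\dim\pi$ is its {\it slope}, the largest $v$ with $\pi(I^v)\neq1$.

\item For an irreducible complex character $\chi$ of $S$, we write $w(\chi)$ for $\chi(1)$ times the number of $I$-conjugates of $\chi$.
\end{itemize}

\section{Review and improvements of the local estimates}

Let $I$ be a wild local group, with last lower jump $i$ and last upper jump $\sigma$. We put
$$q=|I^\sigma|,\qquad n=|I|/q,\qquad\sigma=a/D\ \text{ in lowest terms},\qquad D=D_0D_1,$$
where $D_0$ is prime to $p$ and $D_1$ is a power of $p$. The first lemma is standard.

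\begin{lemma}\label{basic}

i) The integer $|I|\delta(I)$ is divisible by $m$, and $\delta(I)=\sigma-i/|I|$.

ii) We have $D_0\mid m$, and $m\sigma$ has denominator $D_1$. The group $I^\sigma$ is elementary abelian and central in $S$. Every orbit of $I$ on its non-trivial characters has $D_0$ elements. In particular $D_0\mid q-1$.

iii) If an irreducible character $\chi$ of $S$ is non-trivial on $I^\sigma$, then $D\leq w(\chi)$. If $I$ has a $p'$-representation of dimension $\leq N$ which is non-trivial on $I^\sigma$, there is such a $\chi$ with $w(\chi)\leq N$.

iv) We have $s(I)\geq\sigma/4$, unless $|I|=2$ and $i=1$, in which case $s(I)=0$.
\end{lemma}

\begin{proof}
For $j\geq1$ the group $I_j/I_{j+1}$ embeds in $k$. The group $S$ acts trivially on it, and a generator of $I/S$ acts by $\zeta^j$, where $\zeta$ has order $m$ \cite[IV, \S2]{Se}. So the non-trivial elements, and the non-trivial characters, have orbits of size $m/(m,j)$. Hence $m$ divides each term of
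$$|I|\delta(I)=\sum_{j\geq1}j\,(|I_j|-|I_{j+1}|).$$
Moreover $|I|\sigma=\sum_{j=1}^i|I_j|=|I|\delta(I)+i$. This proves i). It also gives $m|S|\sigma\equiv i\bmod m$, so $D_0=m/(m,i)$, and ii) follows.

In iii), the restriction of $\chi$ to $I^\sigma$ is a multiple of one non-trivial character, so $\chi$ has at least $D_0$ conjugates. Since $\Sw\chi=\chi(1)m\sigma$ is an integer, $D_1\mid\chi(1)$. For the second assertion, the restriction of the representation to the $p$-group $S$ is semisimple, and its Brauer character is an ordinary character invariant under $I$.

For iv), note that $\delta(I)\geq\sigma(1-1/q)\geq\sigma/2$. If $|I|\delta(I)\geq2$, then $s(I)\geq\delta(I)/2$. If $|I|\delta(I)=1$, then $|S|=2$, $i=1$, and $m=1$ by i).
\end{proof}

For an irreducible representation $\pi$ of dimension $d$ and slope $v_0>0$, put
$$\Theta(\pi)=\int_0^{v_0}\dim\End_{I^v}(\pi)\,dv=d\,\Sw\pi-\Sw(\End\pi).$$
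The next lemma belongs to the circle of ideas around the conductor formula for pairs. The case $\dim\pi=D$, where equality holds, is in Bushnell and Henniart \cite{BH}. We give a proof based on the work of Laumon and Katz.

\begin{lemma}\label{fourier}
Assume that $I$ is a $p$-group. If $\pi$ is an irreducible representation of dimension $d$ which is non-trivial on $I^\sigma$, then $\Theta(\pi)\leq d^2\sigma/D$.
\end{lemma}

\begin{proof}
This is clear if $D=1$, so assume that $p\mid D$. Put $A=\Sw\pi=d\sigma$, and regard $\pi$ as an $\ell$-adic representation with $\ell\neq p$. We use three known results.

\begin{itemize}
\item A Galois $p$-extension of $k((t))$ extends to a cover of $\PP^1$ with the same group, branched only at $t=0$ (Harbater; see \cite{Ka1}). So $\pi$ is the monodromy at $0$ of an irreducible lisse sheaf $\mathcal F$ on $\PP^1-\{0\}$.

\item By Laumon's stationary phase \cite[\S\S2.3, 2.4]{La}, the Fourier transform $\mathcal G$ of the extension of $\mathcal F$ by zero to the affine line is an irreducible middle extension. It is lisse of rank $d+A$ on $\Gm$. Its monodromy $\pi'$ at $\infty$ is the local Fourier transform of $\pi$, which is irreducible with $\Sw\pi'=A$. At $0$ the inertia invariants have dimension $A$, and inertia acts trivially on the quotient by the invariants, because $\mathcal F$ is unramified at $\infty$.

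\item If an irreducible middle extension and its Fourier transform are both middle extensions, they have the same index of rigidity $\chi(\PP^1,j_*\End)$, where $j$ is the inclusion of the lisse locus \cite[\S3.0]{Ka2}.
\end{itemize}

The monodromy of $\mathcal G$ at $0$ is therefore unipotent, with $d$ Jordan blocks of size $2$ and $A-d$ of size $1$. Its commutant has dimension $A^2+d^2$. By the Euler--Poincar\'e formula, the equality of the two indices reads
$$d^2-\Sw(\End\pi)+1=-\Sw(\End\pi')+(A^2+d^2)+1.$$
Consequently
$$\Theta(\pi')=(d+A)A-\Sw(\End\pi')=dA-\Sw(\End\pi)=\Theta(\pi).$$

The slope of $\pi'$ is $A/(d+A)=a/(a+D)$, and its denominator $a+D$ is prime to $p$. After a twist by a tame character, $\pi'$ has finite image. By Lemma \ref{basic} ii) and Clifford's theorem, the last ramification group of this image acts through $a+D$ distinct characters with equal multiplicities. So the integrand defining $\Theta(\pi')$ is at most $(d+A)^2/(a+D)$, and
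$$\Theta(\pi')\leq\frac{A(d+A)}{a+D}=\frac{Ad}{D}=\frac{d^2\sigma}{D}.\qedhere$$
\end{proof}

\begin{proposition}\label{local}
For every wild local group, $i/n\leq\sigma/D_1$.
\end{proposition}

\begin{proof}
Choose an irreducible representation $\pi$ of $S$, with character $\chi$, which is non-trivial on $I^\sigma$. This subgroup acts by scalars. So for $0<v\leq m\sigma$,
$$\dim\End_{S^v}(\pi)=\frac1{|S^v|}\sum_{x\in S^v}|\chi(x)|^2\geq\frac{q\,\chi(1)^2}{|S^v|}.$$
Since $i=\int_0^\sigma[I:I^v]\,dv$, Lemma \ref{fourier} applied to $S$ gives
$$\frac in=\int_0^\sigma\frac{q\,dv}{|I^v|}=\frac1m\int_0^{m\sigma}\frac{q\,dv}{|S^v|}\leq\frac{\Theta(\pi)}{m\chi(1)^2}\leq\frac{\sigma}{D_1}.\qedhere$$
\end{proof}

\begin{remark}\rm
Take the wild inertia group at $\infty$ of $W^p-W=f(X)$ with $\deg f=1+p^r$, and suppose that its order $pn$ exceeds $p^{r+1}$. Then $i=1+p^r$, $\sigma=1+p^r/n$ and $D_1=n/p^r$. The proposition becomes $n\leq p^{2r}$, which is Stichtenoth's bound as stated in \cite{LM}. So the proposition extends that bound to all local groups.
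\end{remark}

We can now prove a more precise form of Theorem \ref{A} a).

\begin{theorem}\label{cubic}
Let $N\geq1$ and assume that $h>2^{18}N^3$. There is a point of $C$ with wild inertia group $I\subset G$ such that $I^\sigma$ acts trivially in every $p'$-representation of $G$ of dimension $\leq N$.
\end{theorem}

\begin{proof}
Put $\Delta=1/h$. Suppose that every inertia group is tame or is the exception in Lemma \ref{basic} iv). Then each term of the sum in \eqref{RH} has the form $1-1/e$ with $e\in\{2,3,\dots,\infty\}$, and Hurwitz's argument gives $\Delta\geq1/42$. This is excluded, so we may fix a wild inertia group $I$ with $s(I)\geq\sigma/4$.

Suppose that some $p'$-representation of dimension $\leq N$ is non-trivial on $I^\sigma$. Then $D\leq N$ by Lemma \ref{basic} iii). We shall show that $\Delta\geq2^{-18}N^{-3}$, a contradiction.

In \eqref{RH} a tame branch point contributes at least $1/2$, and a wild one at least $1$. Hence either $\Delta\geq s(I)\geq1/(4D)$, or $C/G$ is rational with at most one other branch point, which is tame. In the second case
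$$\Delta=s(I)-1/e,$$
where $e$ is prime to $p$, and $e=1$ if there is no other branch point. If $e\sigma\geq8$, then $\Delta\geq\sigma/8\geq1/(8D)$. So we may assume that
\begin{equation}\label{ae}
ae<8D.
\end{equation}
Put $b=ae-D$ and $x=\sigma-1/e=b/(eD)$. By Lemma \ref{basic} i),
\begin{equation}\label{main}
q\Delta=qx-\frac{i+1}{n}.
\end{equation}
As $\Delta>0$, the integer $b$ is positive.

If $qx\geq4\sigma/D_1$, Proposition \ref{local} gives $(i+1)/n\leq2\sigma/D_1\leq qx/2$. Then $\Delta\geq x/2\geq1/(16D^2)$. Otherwise $qb<4e\sigma D_0<32D_0$. Since $q>D_0$, we may therefore assume that
\begin{equation}\label{qb}
q<32D_0,\qquad b\leq31.
\end{equation}

Let $\kappa=b(q-1)/D_0$. It is a positive integer, and $(q-1)x=\kappa/(eD_1)$. Proposition \ref{local} gives $i/n\leq(x+1/e)/D_1$. Substituting in \eqref{main}, we get
$$q\Delta\geq\eta-\frac1n,\qquad\text{where}\quad\eta=x\Big(1-\frac1{D_1}\Big)+\frac{\kappa-1}{eD_1}.$$
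Either $\eta=0$ or $\eta\geq1/(2eD)$.

\medskip
Case 1. $\eta>0$ and $n\geq4eD$. Then $\Delta\geq1/(4eDq)\geq2^{-10}D^{-3}$, by \eqref{ae} and \eqref{qb}.

\medskip
Case 2. $\eta>0$ and $n<4eD$. Then $n<32D^2$. The number
$$M=e|I|\Delta=e|I|\delta(I)-e-|I|$$
is a positive integer, congruent to $-e$ modulo $m$ and hence modulo $D_0$. Since $ae\equiv b\bmod D_0$, the positive integer $aM+b$ is divisible by $D_0$. So $D_0\leq aM+b\leq32aM$, and
$$\Delta=\frac{M}{eqn}\geq\frac{1}{32}\cdot\frac{1}{ae}\cdot\frac{D_0}{q}\cdot\frac1n\geq2^{-18}D^{-3}.$$

Case 3. $\eta=0$. Then $D_1=\kappa=1$, so $b=1$, $D=q-1$ and $ae=q$. As $e$ is prime to $p$, we get $e=1$ and $\sigma=q/(q-1)=qx$. Let $\bar I=I/I^\sigma$. We have $\delta(\bar I)=\int_0^\sigma(1-q/|I^v|)dv=\sigma-i/n$, so \eqref{main} becomes $q\Delta=s(\bar I)$. This is positive. Hence $\bar I$ is wild, and $q\Delta\geq\bar\sigma/4$ by Lemma \ref{basic} iv), where $\bar\sigma$ is the last upper jump of $\bar I$.

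Choose $\chi$ as in Lemma \ref{basic} iii), with $w(\chi)\leq N$. If $\chi(1)>1$, let $\chi'$ be a non-trivial irreducible constituent of $\chi\bar\chi$. If $\chi(1)=1$, let $\chi'=\chi^p$. This is non-trivial, because the slope $m\sigma$ of $\chi$ is divisible by $p$, whereas a character of order $p$ has slope prime to $p$. In both cases $\chi'$ is trivial on $I^\sigma$ and $w(\chi')\leq N^2$.

Let $v$ be the largest number such that $\chi'$ is non-trivial on $I^v$. Apply Lemma \ref{basic} iii) to the quotient of $I$ by the ramification group following $I^v$. It shows that $v$ has denominator at most $N^2$. Thus $\bar\sigma\geq v\geq N^{-2}$. As $q=D+1\leq2N$, we obtain $\Delta\geq1/(8N^3)$.
\end{proof}

\section{Small representations - Structure of the groups - Realization}

\subsection{Small representations}

For $N\geq1$, let $H(N)$ be the subgroup generated by the $p$-elements of $G$ which act trivially in all $p'$-representations of dimension $\leq N$. It is normal in $G$, and it decreases as $N$ grows.

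\begin{proposition}\label{rational}
If $h>2^{18}N^3$, then $C/H(N)\simeq\PP^1$, and $G/H(N)$ stabilizes a point or a pair of points of this line. In particular $G/H(N)$ is cyclic, dihedral or affine. So it is solvable, and its $p$-subgroups are abelian.
\end{proposition}

\begin{proof}
Write $H=H(N)$, $B=G/H$ and $Y=C/H$. The $p'$-representations of $G$ of dimension $\leq N$ factor through $B$, and every $p$-element of $B$ lifts to a $p$-element of $G$. Therefore:

\medskip
$(*)$ every non-trivial $p$-element of $B$ acts non-trivially in some $p'$-representation of $B$ of dimension $\leq N$.
\medskip

If $g(Y)\geq2$, the Hurwitz formula for $C\to Y$ gives $h(Y,B)\geq h$. Then $(*)$ contradicts Theorem \ref{cubic} for $(Y,B)$.

If $g(Y)=1$, then $C\to Y$ is ramified. Point stabilizers in $B$ have order at most $24$, so there are at least $|B|/24$ branch points. Hence $(2g-2)/|H|\geq|B|/48$, that is $h\leq48$, which is false. So $Y\simeq\PP^1$.

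By Theorem \ref{cubic}, the set of wild branch points of $C\to Y$ is not empty. It is stable under $B$. Suppose that $B$ stabilizes no point and no pair. Then this set has at least three elements, so $(2g-2)/|H|\geq1$ and $h\leq|B|$.

By Dickson's classification \cite[Theorem A.8]{HKT}, either $|B|\leq60$, or $B$ is $\PSL_2(q)$ or $\PGL_2(q)$ with $q$ a power of $p$. In the latter cases the diagonal torus has orbits of size at least $(q-1)/2$ on the non-trivial characters of the unipotent subgroup. So $(*)$ gives $q\leq2N+1$, and $|B|\leq27N^3$. In every case $h\leq|B|$ contradicts the hypothesis.
\end{proof}

\subsection{The structure theorem}\label{structure}

We refer to \cite[Ch.~2]{GLS} for the orders and automorphisms of the groups of Lie type. The rank is that of the underlying algebraic group.

\begin{lemma}\label{simple}
There is an absolute constant $c_0\geq1$ such that every non-abelian finite simple group $T$ satisfies the following.

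i) $|\Out T|\leq c_0\log|T|$.

ii) If $T$ is not of Lie type in characteristic $p$, then $\Aut T$ has a faithful $p'$-representation of dimension $\leq c_0\log|T|$.
\end{lemma}

\begin{proof}
We use the classification. Finitely many groups can be handled by the regular representation and the choice of $c_0$. For alternating groups, use the permutation representation of the symmetric group.

Let $T$ be of Lie type and rank $r$ over a field with $\ell^f$ elements. Then $\log|T|\gg r^2f$ and $|\Out T|\ll rf$. The group of inner-diagonal automorphisms has index $\ll f$ in $\Aut T$. It lies in the adjoint algebraic group, and so acts on its Lie algebra, which has dimension $\ll r^2$. Induce this representation to $\Aut T$. The result has characteristic $\ell$ and dimension $\ll r^2f$. It is non-trivial on $T$, hence faithful.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{B}]
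The action of $G$ on $H^1(C,{\mathbb Q}_\ell)$ is faithful. So Theorem \ref{cubic} gives $|G|\leq2^{22}g^4$, whence $\log|G|\leq26\log g$. Put $N=c_0\log|G|$ and $c_1=2^{19}(26c_0)^3$. Then $h>2^{18}N^3$, and Proposition \ref{rational} applies to $H=H(N)$.

Consider a chief factor of $G$ which is not a $p$-group. If it is abelian, it is a representation over some $\F_\ell$, $\ell\neq p$, of dimension $\leq\log|G|$. So $H$ centralizes it.

Otherwise it is $T^d$ with $T$ simple, and $G$ acts on it through $\Aut T\wr{\mathfrak S}_d$. The group $\Out T\wr{\mathfrak S}_d$ has a faithful complex representation of dimension $d\,|\Out T|\leq N$. So $H$ acts on $T^d$ by inner automorphisms. If $T$ were not of Lie type in characteristic $p$, Lemma \ref{simple} ii) would show in the same way that $H$ centralizes $T^d$. This is impossible, since $G/H$ is solvable. Thus all non-abelian composition factors of $G$ are of Lie type in characteristic $p$.

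Let $P$ be the largest normal $p$-subgroup of $G$, and $\bar G=G/P$. The Fitting subgroup $\Fit$ of $\bar G$ has order prime to $p$. Let $E$ be the layer of $\bar G$, that is, the central product of its subnormal quasisimple subgroups. Recall that $E$ commutes with $\Fit$, and that the centralizer of $E\cdot\Fit$ lies in $\Fit$ \cite[\S31]{As}. Let $L$ be the inverse image of $E$ in $G$. Then a) and b) hold.

We claim that $H\subset L$. Let $x\in\bar G$ be the image of a $p$-element of $H$. It centralizes the chief factors of $\bar G$ inside $\Fit$. By coprimality it centralizes $\Fit$. The group $E/Z(E)$ is a direct product of non-abelian chief factors, so there is $y\in E$ such that $xy^{-1}$ centralizes $E/Z(E)$. As $E$ is perfect, $xy^{-1}$ centralizes $E$. It also centralizes $\Fit$, so it lies in $\Fit$.

Thus $x$ is a $p$-element of $E\cdot\Fit$. Since $E$ is normal of index prime to $p$ in this group, $x\in E$. This proves the claim, because $H$ is generated by $p$-elements.

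Hence $C/L$ is a quotient of $C/H\simeq\PP^1$, and $G/L$ stabilizes a point or a pair of points on it. This is c).
\end{proof}

\subsection{Nilpotency class of $p$-groups}

The following lemma is elementary, and we claim no novelty for it. See \cite{IM} for related bounds on the class in terms of character degrees.

\begin{lemma}\label{class}
Let $\Sigma$ be a $p$-group of class $c\geq2$ whose non-linear irreducible characters all have degree $\geq r$. Then $|\Sigma|\geq p\,r^c$.
\end{lemma}

\begin{proof}
Write $\gamma_j=\gamma_j(\Sigma)$. It is enough to show that $|\gamma_1/\gamma_2|\geq r^2$, and that $|\gamma_j/\gamma_{j+1}|\geq r$ for $2\leq j<c$. Fix $j<c$. Dividing by a normal subgroup of $\Sigma$ of index $p$ in $\gamma_{j+1}$, we may assume that $\gamma_{j+1}$ is central of order $p$.

If $j=1$, a non-linear irreducible character $\chi$ satisfies $r^2\leq\chi(1)^2\leq[\Sigma:Z(\Sigma)]\leq|\gamma_1/\gamma_2|$.

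Let $j\geq2$, and let $U$ be the centralizer of $\gamma_j$. The commutator pairing $\Sigma\times\gamma_j/\gamma_{j+1}\to\gamma_{j+1}$ shows that $[\Sigma:U]\leq|\gamma_j/\gamma_{j+1}|$. Suppose that $[\Sigma:U]<r$. Then $\Sigma/U'$ has an abelian subgroup of index $<r$, so its irreducible characters have degree $<r$. It is therefore abelian, and $U'=\Sigma'$.

It follows by induction that $\gamma_e(U)=\gamma_e$ for all $e\geq2$. Indeed, by the three subgroups lemma,
$$\gamma_{e+1}=[[\gamma_{e-1}(U),U],\Sigma]\subset[\gamma_2,\gamma_{e-1}(U)]\,[\gamma_e,U]\subset\gamma_{e+1}(U).$$
But then $\gamma_{j+1}=[\gamma_j,U]=1$, a contradiction.
\end{proof}

\begin{proposition}\label{pgroup}
Let $G$ be a $p$-group of class at least $c\geq2$, and put $r=\frac{(p-1)|G|}{2pg}$. Then $|G|\geq p\,r^c$. This is the inequality of Theorem \ref{A} b).
\end{proposition}

\begin{proof}
We may assume that $r>1$, so that $1/h<1-1/p$. We first recall why $G$ then fixes a point (compare \cite{MR}).

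The jumps of a $p$-group are $\geq1$, so $s(I_y)\geq1-2/|I_y|$. For $p=2$ it follows that $s(I_y)$ is $0$ or at least $1/2$. If there were exactly two branch points on a rational quotient, \eqref{RH} would give $1/h\geq1-1/p$. More branch points, or a quotient of positive genus, would give $1/h\geq1$. So $C/G\simeq\PP^1$, with one branch point. Its inertia group is $G$, since otherwise it would lie in a normal subgroup of index $p$, giving an \'etale cover of $\PP^1$ of degree $p$.

Now \eqref{RH} becomes
$$\frac{2g}{|G|}=\int_1^\sigma\Big(1-\frac1{|G^v|}\Big)dv\geq\Big(1-\frac1p\Big)(\sigma-1),$$
so $\sigma\leq1+1/r$. As $G/G_2$ is abelian, a non-linear irreducible representation has slope in $(1,1+1/r]$. Its Swan conductor is an integer, so its dimension is at least $r$. Apply Lemma \ref{class}.
\end{proof}

For $c=2$, another proof by characters is given in \cite[Proposition 3.2]{Kz}. That paper also uses representations in characteristic $\neq p$, and their endomorphism algebras, to bound solvable groups.

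\subsection{Application to groups of order at least $g^{1+\varepsilon}$}

\begin{proof}[Proof of Theorem \ref{C} a)]
We have $h\geq|G|^{\varepsilon/2}/2$. Put
$$N=|G|^{\varepsilon/13},\qquad\tau=\log|G|/\log N=13/\varepsilon.$$
For $g\geq g_0(\varepsilon)$, Theorem \ref{B} applies, $h>2^{18}N^6$, and $N\geq(c_0\log|G|)^2$. So Proposition \ref{rational} applies to both $N$ and $N^2$. Moreover $H=H(N)$ lies in $L$, by \S\ref{structure}. Put $B=G/H$.

\medskip
{\it The ranks.} Let $T^d$ be a non-abelian chief factor, with $T$ of rank $r$ over $\F_q$. The group $T$ has a proper subgroup of index $q^{O(r)}$: take a point stabilizer in the classical cases, and the trivial subgroup in the others. So $\Aut T$ has a faithful permutation representation of degree $q^{O(r)}$.

As $B$ is solvable, $H$ acts non-trivially on $T^d$. Hence $N<d\,q^{O(r)}$. Since $d\leq\log|G|\leq N^{1/2}$, we get $r\log q\gg\log N$. Therefore $\log|T|\gg r^2\log q\gg r\log N$. Summing over the factors of $L/P$ gives $\sum r\ll\tau$.

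\medskip
{\it The class.} We shall use the following observation. If $U$ is a quotient of two normal subgroups of $G$ and $|U|\leq N$, then $H$ centralizes $U$. This is seen from the permutation representation on $U$.

Put $R=P\cap H$. If $\gamma_{j+1}(R)\neq1$, then $R$ does not centralize $\gamma_j(R)/\gamma_{j+2}(R)$, so this group has order $>N$. Hence $R$ has class at most $2\tau+1$.

Next we bound the class of $P/R'$, using the series
$$P\supset R\supset R\cap H'\supset[R,H]\supset R'.$$

1. The group $P/R$ embeds in $B$, so it is abelian.

2. The group $R/(R\cap H')$ embeds in $H/H'$, which is an abelian $p$-group. If $P=R$, then $P$ acts trivially on it. Otherwise $B$ has a non-trivial normal $p$-subgroup, so $B=V\rtimes\Z/m\Z$ is affine, with translation group $V\neq1$. The orbits of $B$ on the non-trivial characters of $V$ have size $m$, so $m\leq N$ by $(*)$.

Let $\Sigma$ be the inverse image of $V$ in $G/H'$. It is a $p$-group of index $m$ which contains $H/H'$ and the image of $P$. An irreducible representation of $\Sigma$ of degree $\leq N$ induces a representation of $G$ of dimension $\leq N^2$. The latter factors through $G/H(N^2)$, whose $p$-subgroups are abelian. So the given representation of $\Sigma$ is linear. By Lemma \ref{class}, $\Sigma$ has class at most $\tau$. Thus $P$ acts on $R/(R\cap H')$ with a central series of length at most $\tau$.

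3. Since $[P,H]\subset R$, the three subgroups lemma gives $[H',P]\subset[R,H]$. So $P$ centralizes $(R\cap H')/[R,H]$.

4. Let $W=[R,H]/R'$. The group $H/R$ is a normal subgroup of $E$ generated by $p$-elements, and $Z(E)$ has order prime to $p$. So $H/R$ is a product of components of $E$, and it is perfect. It follows that $[W,H]=W$.

The actions of $P$ and $H$ on $R/R'$ commute. Therefore the groups $W_0=W$, $W_{j+1}=[W_j,P]$ all satisfy $[W_j,H]=W_j$. Each non-zero quotient $W_j/W_{j+1}$ thus has order $>N$, and there are at most $\tau$ of them.

\medskip
Altogether $P/R'$ has class at most $2\tau+2$. By Stewart's form of Hall's criterion \cite{Ste}, if a normal subgroup $R$ of $P$ has class $c$ and $P/R'$ has class $d$, then $P$ has class at most $cd+(c-1)(d-1)$. So the class of $P$ is $O(\tau^2)$.
\end{proof}

\subsection{Realization of the groups of Lie type}\label{realization}

We pull back the Lang map along a curve in an algebraic group, as Nori did for covers of the affine line \cite{No}. The point is to choose the curve so that the wild ramification is very small. In this paragraph the constants depend on $p$ and on the Lie type.

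\begin{proof}[Proof of Theorem \ref{C} b)]
The group $\PSL_2(q)$ embeds in $\PGU_3(q)$, so it acts on the Hermitian curve of genus $q(q-1)/2$. This settles type $A_1$, which we now exclude.

Let $\bG\subset{\rm SL}_n$ be the split simply connected group over $\F_p$ of the given type. The groups in question are $T=\Gamma/Z(\Gamma)$, where
$$\Gamma=\bG^F,\qquad F(y)=\varphi(y)^{(Q)}.$$
Here $Q$ is a power of $p$, and $(Q)$ raises the entries to the $Q$-th power. The map $\varphi$ is fixed: it is the identity, a graph automorphism or a special isogeny, and it is given by polynomials over $\F_p$ of degree $\leq d$ \cite[Ch.~2]{GLS}. For large $Q$ the group $\Gamma$ is quasisimple, $|Z(\Gamma)|\ll1$, and $\log|T|\ll\log Q$.

Over a field with a valuation $v$ trivial on $k$, let $\|y\|\geq0$ be the largest value of $-v$ on the entries of $y\in\bG$. As $\varphi$ is finite, $\|y\|\ll\|\varphi(y)\|$. If $y^{-1}F(y)=A$, then $Q\|\varphi(y)\|\leq\|y\|+\|A\|$. So for large $Q$,
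\begin{equation}\label{height}
\|y\|\ll\|A\|/Q.
\end{equation}

Fix a non-trivial cocharacter $\mu$ of $\bG$ over $\F_p$, and put $\lambda=\varphi\circ\mu$. Then $F(\mu(w))=\lambda(w)^Q$. For $z\in\bG$, the equation
$$y^{-1}F(y)=z\lambda(t)$$
defines an \'etale $\Gamma$-torsor $Y_z$ over $\Gm$, by the Lang--Steinberg theorem.

\medskip
{\it Connectedness.} The total space of the family $(Y_z)$ is isomorphic to $\bG\times\Gm$ by $(y,t)$, so it is irreducible. For generic $z$, the geometric monodromy group $\Gamma_0$ is therefore normal in $\Gamma$. A geometric component has degree $|\Gamma_0|$ over $\Gm$. On it the entries of $y$ have poles only above $0$ and $\infty$, of total order $\ll|\Gamma_0|/Q$ by \eqref{height}. They are not all constant, so $|\Gamma_0|\gg Q$.

For large $Q$ the group $\Gamma_0$ is thus not central, and $\Gamma_0=\Gamma$. Hence $Y_z$ is connected for all $z$ in a dense open subset. Fix such a $z\in\bG(k)$, and let $Y$ be the smooth completion of $Y_z$.

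\medskip
{\it Ramification.} Let $I$ be an inertia group above $0$ or $\infty$. Make the tame base change $t=w^{Q-1}$, $w=u^{Q-1}$. The new local base field is $K=k((\varpi))$ with $\varpi=u^{\pm1}$, and we normalize $v(\varpi)=1$. The new inertia group $\tilde I$ satisfies $\delta(\tilde I)=(Q-1)^2\delta(I)$. The matrix $x=y\mu(w)^{-1}$ satisfies
$$x^{-1}F(x)=A,\qquad A=\mu(w)z\lambda(w)^{-1}.$$
We have $\|A\|\ll Q$, so $\|x\|\ll1$ by \eqref{height}.

Choose an integer $\nu\ll1$ such that $X=\varpi^\nu x$ and $\varpi^{\nu(dQ-1)}A$ are integral. The entries of $X$ generate the local extension. They solve the system of $n^2$ equations
$$\big(\varpi^{\nu d}\varphi(\varpi^{-\nu}X)\big)^{(Q)}-\varpi^{\nu(dQ-1)}XA=0,$$
whose coefficients lie in $k[[\varpi]]$. Since $\det A=1$ and $Q$-th powers have derivative zero, its Jacobian determinant is $\pm\varpi^{n^2\nu(dQ-1)}$.

Such a Jacobian lies in the Noether different of the order $k[[\varpi]][X]$, and hence in the different of $K(X)/K$ \cite[\S10]{Ku}. Therefore $\delta(\tilde I)\ll Q$, and $\delta(I)\ll1/Q$.

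\medskip
The Hurwitz formula now gives $(2g(Y)-2)/|\Gamma|\leq c/Q$ for a constant $c$. The same bound holds for the action of $T$ on $C=Y/Z(\Gamma)$. This curve has genus $g\geq2$, because $T$ is neither solvable nor a subgroup of $\PGL_2(k)$. So $g\ll|T|/Q$. Together with $\log|T|\ll\log Q$, this proves the assertion.
\end{proof}

\subsection{Examples}\label{examples}

It remains to prove the assertions of optimality.

\medskip
{\it The exponent in Theorem \ref{A} a).} Let $q>2$ be a power of $p$. The Hermitian curve $\mathcal H:W^q+W=X^{q+1}$ has genus $q(q-1)/2$. Its automorphism group $U=\PGU_3(q)$ has order $q^3(q^3+1)(q^2-1)$ \cite{HKT}. Hence
$$h(\mathcal H,U)=q^3(q^3+1)\frac{q-1}{q-2}>q^6,$$
while $U$ acts faithfully on $H^1(\mathcal H,{\mathbb Q}_\ell)$, of dimension $q^2-q$.

\medskip
{\it The threshold in Theorem \ref{B}.} Choose $\ell\in\{2,3\}$ different from $p$. Let $C\to\mathcal H$ be the maximal abelian \'etale cover of exponent $\ell$. (A cover of this kind, with $q=3$, appears in \cite{Kz}.) Its group is $A\simeq(\Z/\ell\Z)^{q^2-q}$. The lifts of the elements of $U$ form a group $G$ with $G/A=U$. We have $h(C,G)=h(\mathcal H,U)>q^6$ and $\log g\ll q^2$, so
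$$|G|\gg g(\log g)^3.$$

The kernel of the action of $U$ on $A$ is an $\ell$-group, because $U$ acts faithfully on the Tate module. It is trivial, because $U$ is almost simple. So $A$ is its own centralizer in $G$.

A normal $p$-subgroup centralizes $A$, so $P=1$. A normal central product of quasisimple groups centralizes every abelian normal subgroup, so $L=1$. But $G$ is not solvable, and c) fails.

\medskip
{\it Theorem \ref{A} b).} The curve $W^p-W=X^{1+p^r}$ has genus $(p-1)p^r/2$ and carries an extraspecial group of order $p^{2r+1}$ \cite{LM}. This gives equality for $c=2$.

Now let $2\leq c<p$, and let $q$ be a power of $p$. Let $C$ be the compositum of the covers $W^p-W=f(X)$ with
$$f\in M=\F_pX^c+\F_qX^{c-1}+\dots+\F_qX.$$
Its degree over the line is $|M|=pq^{c-1}$. Its genus is the sum of the genera of the subcovers of degree $p$, so $g\leq(c-1)pq^{c-1}/2$.

The translations by $\F_q$ preserve $M$ modulo constants, and their lifts form a group $G$ of order $pq^c$. The $(c-1)$-st difference of $X^c$ is not constant, so $G$ has class at least $c$. Finally
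$$g\leq\frac{(c-1)p}{2}\left(\frac{|G|}{p}\right)^{1-1/c},$$
and letting $q$ grow shows that the exponent cannot be raised.

\begin{thebibliography}{HKT}

\bibitem[As]{As} M.~Aschbacher, \emph{Finite group theory}, 2nd ed., Cambridge University Press, 2000.

\bibitem[BH]{BH} C.~J.~Bushnell, G.~Henniart, \emph{Local Langlands correspondence and ramification for Carayol representations}, arXiv:1611.09258.

\bibitem[GK]{GK} M.~Giulietti, G.~Korchm\'aros, \emph{Algebraic curves with many automorphisms}, Adv. Math. 349 (2019), 162--211.

\bibitem[GLS]{GLS} D.~Gorenstein, R.~Lyons, R.~Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem[Gu]{Gu} R.~Guralnick, \emph{Monodromy groups of coverings of curves}, in Galois groups and fundamental groups, MSRI Publ. 41 (2003), 1--46.

\bibitem[He]{He} H.-W.~Henn, \emph{Funktionenk\"orper mit gro\ss er Automorphismengruppe}, J. Reine Angew. Math. 302 (1978), 96--115.

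\bibitem[HKT]{HKT} J.~W.~P.~Hirschfeld, G.~Korchm\'aros, F.~Torres, \emph{Algebraic curves over a finite field}, Princeton University Press, 2008.

\bibitem[IM]{IM} I.~M.~Isaacs, A.~Moret\'o, \emph{The character degrees and nilpotence class of a $p$-group}, J. Algebra 238 (2001), 827--842.

\bibitem[Ka1]{Ka1} N.~M.~Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier 36 (1986), no.~4, 69--106.

\bibitem[Ka2]{Ka2} N.~M.~Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139, Princeton University Press, 1996.

\bibitem[Kz]{Kz} A.~Kazemifard, \emph{Sharp bounds for solvable automorphism groups of curves in odd characteristic}, arXiv:2612.21070.

\bibitem[KT]{KT} G.~Korchm\'aros, M.~Timpanella, \emph{Nakajima's bound for ordinary curves is not asymptotically sharp}, arXiv:2612.29657.

\bibitem[Ku]{Ku} E.~Kunz, \emph{K\"ahler differentials}, Vieweg, 1986.

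\bibitem[LP]{LP} M.~Larsen, R.~Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011), 1105--1158.

\bibitem[La]{La} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987), 131--210.

\bibitem[LM]{LM} C.~Lehr, M.~Matignon, \emph{Automorphism groups for $p$-cyclic covers of the affine line}, Compositio Math. 141 (2005), 1213--1237.

\bibitem[MR]{MR} M.~Matignon, M.~Rocher, \emph{Smooth curves having a large automorphism $p$-group in characteristic $p>0$}, Algebra Number Theory 2 (2008), 887--926.

\bibitem[Mo]{Mo} M.~Montanucci, \emph{On algebraic curves with many automorphisms in characteristic $p$}, arXiv:2001.07514.

\bibitem[No]{No} M.~V.~Nori, \emph{Unramified coverings of the affine line in positive characteristic}, in Algebraic geometry and its applications, Springer, 1994, 209--212.

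\bibitem[Ro]{Ro} M.~Rocher, \emph{Large $p$-group actions with $|G|/g^2\geq4/(p^2-1)^2$}, arXiv:0804.3494.

\bibitem[Se]{Se} J.-P.~Serre, \emph{Local fields}, Graduate Texts in Math. 67, Springer, 1979.

\bibitem[Ste]{Ste} A.~G.~R.~Stewart, \emph{On the class of certain nilpotent groups}, Proc. Roy. Soc. London Ser. A 292 (1966), 374--379.

\bibitem[St]{St} H.~Stichtenoth, \emph{\"Uber die Automorphismengruppe eines algebraischen Funktionenk\"orpers von Primzahlcharakteristik I, II}, Arch. Math. 24 (1973), 527--544 and 615--631.

\bibitem[Ta]{Ta} S.~Tafazolian, \emph{A classification of zero $p$-rank curves with large automorphism groups in odd characteristic}, arXiv:2609.33185.

\end{thebibliography}
\end{document}
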